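# Compactification of singular monopoles and the Langlands dual group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $L^2$ metric on moduli spaces of monopoles with Dirac singularities on the product of an interval and a Riemann surface, for every compact simple gauge group and arbitrary singular charges. These spaces are non-compact because monopoles can bubble at the singularities. We show that near every bubbling stratum, of any depth, the metric is quasi-isometric to the product of a ball and a cone. We deduce that the $L^2$ harmonic forms make up the representation of the Langlands dual group predicted by Kapustin and Witten.

## 1. Introduction

In this paper we determine how the $L^2$ metric on a moduli space of singular monopoles degenerates at its ends, and use the answer to compute its $L^2$ harmonic forms.

We first recall the moduli space. Let $G$ be a compact simple Lie group, of adjoint type so that all charges are allowed. Let $\Sigma$ be a closed Riemann surface and give $Y=[t_-,t_+]\times\Sigma$ a product metric. Fix distinct interior points $p_1,\dots,p_n$ and dominant coweights $\lambda_1,\dots,\lambda_n$. We assume that the metric of $\Sigma$ is flat near the projections of the $p_j$; it is otherwise arbitrary.

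A *monopole* consists of a connection $A$ and a Higgs field $\Phi$ on a principal $G$-bundle over $Y\setminus\{p_j\}$, trivialized over $t=t_-$. It is required to satisfy
$$*F_A=\nabla_A\Phi,\qquad A|_{t=t_-}=0,\qquad \Phi|_{t=t_+}=0, \tag{1.1}$$
and to have a Dirac singularity of charge $\lambda_j$ at $p_j$ (see §2.2). The isomorphism classes form a complex manifold $\mathcal M$ of dimension $d=\sum_j\langle2\rho,\lambda_j\rangle$, where $2\rho$ is the sum of the positive roots. It carries the Kähler metric $g_{\mathcal M}$ given by
$$\|(a,\phi)\|^2=\inf_\xi\int_Y|a-\nabla_A\xi|^2+|\phi-[\Phi,\xi]|^2, \tag{1.2}$$
where $\xi$ runs over infinitesimal gauge transformations vanishing on $t=t_-$.

Unless each $\lambda_j$ is minuscule or zero, $\mathcal M$ is not compact. Part of a monopole can shrink onto $p_j$ and screen its charge to some $\mu_j<\lambda_j$; this is *monopole bubbling*. The moduli space is the open stratum of a projective variety $X$ whose strata are labelled by the screened charges. For $n=1$, $X$ is the Schubert variety $\overline{\mathrm{Gr}}{}^{\lambda}$ in the affine Grassmannian.

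Electric-magnetic duality makes two kinds of prediction about harmonic forms on monopole moduli spaces. The first is Sen's conjecture [Se] for smooth monopoles on $\mathbb R^3$, studied in [SS, Hi]. There the difficulty is the metric in regions where monopoles separate. Kottke and Singer [KS] described it near the simplest boundary faces of a compactification, and the programme is continued in [FKS, KR].

The second prediction is due to Kapustin and Witten [KW, §10]; see also [W]. The ground states of the gauge theory in the presence of 't Hooft operators at the $p_j$ are the elements of
$$\mathcal H^q(\mathcal M)=\{u\in L^2\Omega^q(\mathcal M;\mathbb C): du=d^*u=0\}.$$
Duality exchanges 't Hooft and Wilson operators, so these states should form the representation $V^{\lambda_1}\otimes\dots\otimes V^{\lambda_n}$ of the Langlands dual group $G^\vee$. Kapustin and Witten check this by replacing $L^2$ cohomology with the intersection cohomology of $X$, in the spirit of [CGM], and then using the geometric Satake correspondence [L, Gi, MV]. For minuscule charges the replacement is ordinary Hodge theory. Otherwise it requires knowledge of $g_{\mathcal M}$ along arbitrarily long chains of nested bubbles, and we know of no earlier proof.

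Our first result supplies this knowledge.

**Theorem 1.1.** *Let $x\in X$ lie on a stratum of complex codimension $c>0$. There is a stratum-preserving homeomorphism from a neighbourhood of $x$ onto the product of a Euclidean ball $\mathbb B$ and the open cone on a compact space $\overline L$. It restricts to a diffeomorphism from the part lying in $\mathcal M$ onto $\mathbb B\times(0,1)_R\times L$, where $L\subset\overline L$ is a manifold of dimension $2c-1$. For some metric $g_L$ on $L$ and some constant $C$,*
$$C^{-1}g_{\mathcal M}\le g_{\mathbb B}+dR^2+R^2g_L\le C\,g_{\mathcal M}. \tag{1.3}$$

The constant is uniform over all of $L$, which is in general incomplete. The second result is the prediction itself.

**Theorem 1.2.** *The minimal and maximal $L^2$ extensions of $d$ on $\mathcal M$ coincide, and*
$$\mathcal H^*(\mathcal M)\cong H^*_{(2)}(\mathcal M)\cong IH^*(X)\cong V^{\lambda_1}\otimes\dots\otimes V^{\lambda_n}. \tag{1.4}$$
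*Forms of degree $q$ correspond to vectors of weight $q-d$ for the cocharacter $2\rho$ of $G^\vee$. If $n=1$, the Kähler form acts on $H^*_{(2)}(\mathcal M)$ as a principal nilpotent element of $\mathfrak g^\vee$.*

For example, let $G=E_8$, $n=1$, and let $\lambda$ be the highest coroot. The total Betti numbers of $\mathcal M$ and $X$ are $240$ and $241$, whereas there are exactly $248$ independent $L^2$ harmonic forms. For $E_8$, $F_4$ and $G_2$, bubbling occurs for every non-zero charge.

**Remark.** The conjecture of [CGM] concerns the Fubini–Study metric. That metric is not quasi-isometric to $g_{\mathcal M}$, since the algebraic coordinates transverse to a stratum are $O(R^2)$. The nearest precedent for (1.3) that we know is the analysis by Groisser and Parker [GP] of the collar of charge-one instanton moduli spaces.

### 1.1. Overview of the construction

We do not glue monopoles, and we never need an approximate solution inside a bubble. In a holomorphic gauge a monopole is a Hermitian metric $h$. The length of a tangent vector is the least $\bar\partial$-energy of a section with prescribed poles (§2). Up to constants, this energy depends on $h$ only through $C^0$ bounds, and such bounds follow from the maximum principle however severe the bubbling is.

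In §3 we use this to replace $g_{\mathcal M}$ by a sum of local norms, one for each singularity. In §4 we compare the local norm on a transverse slice with a norm defined by circle-invariant instantons on $\mathbb C^2$, which is exactly homogeneous under dilations. The link between such instantons and slices in the affine Grassmannian goes back to [Kr, KW, BF]. Theorem 1.1 follows in §5, and Theorem 1.2 is deduced in §6 by Cheeger's method [Ch].

### 1.2. Outlook

Theorem 1.1 gives the metric up to constants, and not an asymptotic expansion of the kind obtained in [KS]. Nor do we treat singular monopoles of non-zero mass on $\mathbb R^3$, where bubbling occurs together with separation into clusters. The estimates of §4 are local to the singularity and should be useful there.

## 2. The Bogomolny equations with Dirac singularities

We regard $G_{\mathbb C}$ as a matrix group through its adjoint representation, and write $g\cdot\xi$ for the action on $\mathfrak g_{\mathbb C}$. A point of $G_{\mathbb C}/G$ is then a positive Hermitian matrix $h$ of determinant one, defining a norm $|\xi|_h^2=\xi^*h\xi$. An upper bound for $h$ therefore implies a lower bound. The signs $\lesssim$ and $\simeq$ denote one-sided and two-sided bounds with uniform constants.

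After rescaling $Y$, the balls of radius $5$ about the $p_j$ are disjoint, flat and interior. We may also suppose that the discs of radius $5$ about their distinct projections to $\Sigma$ are flat and disjoint.

### 2.1. Holomorphic gauge

Two of the three Bogomolny equations say that $\nabla_t-i\Phi$ commutes with $\nabla_{\bar z}$. Let $\Gamma_j$ be the closed vertical segment from $p_j$ to $t=t_+$, and let $\Gamma=\bigcup\Gamma_j$. Parallel transport by $\nabla_t-i\Phi$ extends the trivialization at $t=t_-$ over $Y\setminus\Gamma$.

In this *base frame* the two operators are $\partial_t$ and $\partial_{\bar z}$. The monopole is a map $h:Y\setminus\Gamma\to G_{\mathbb C}/G$, with $\Phi=-\frac i2h^{-1}\partial_th$ and $\nabla_z=\partial_z+h^{-1}\partial_zh$. If the metric of $\Sigma$ is $e^{2\varphi}|dz|^2$, the remaining equation is
$$\mathcal B(h):=\partial_t(h^{-1}\partial_th)+4e^{-2\varphi}\partial_{\bar z}(h^{-1}\partial_zh)=0. \tag{2.1}$$
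The boundary conditions are $h=1$ at $t_-$ and $\partial_th=0$ at $t_+$. Equation (2.1) is invariant under changes of frame $h\mapsto f^*hf$ with $f(z)$ holomorphic. For a $\mathfrak g_{\mathbb C}$-valued function $\eta$ we put
$$\mathcal D\eta=(\partial_t\eta,\ 2e^{-\varphi}\partial_{\bar z}\eta),\qquad E_U(\eta)=\int_U|\mathcal D\eta|_h^2 .$$

Equation (2.1) is a reduction of the Hermitian Yang–Mills equation, about which we use three standard facts.

**(A)** The function $\sigma(h,k)=\log\big(\operatorname{tr}(k^{-1}h)/\dim G\big)$ is non-negative and satisfies $\Delta\sigma\ge-C(|\mathcal B(h)|+|\mathcal B(k)|)$ [Si, Lemma 3.1]. It is bounded exactly when $h\simeq k$, and zero exactly when $h=k$.

**(B)** A $C^0$ bound for a solution in a holomorphic frame gives interior bounds for all its derivatives ([BS, Prop. 1], [JW, App. C]).

**(C)** On a compact Kähler manifold with non-empty boundary, a holomorphic bundle has a unique Hermitian Yang–Mills metric with prescribed boundary values [D]. The heat flow used to find it preserves the class of $G_{\mathbb C}/G$-valued metrics.

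### 2.2. Dirac singularities

Centre the coordinates $(t,z)$ at a singular point and let $r^2=t^2+|z|^2$. The Hopf map is
$$t=\tfrac12(|y_1|^2-|y_2|^2),\qquad z=y_1y_2,\qquad r=\tfrac12|y|^2 .$$
The upper half-axis $\{z=0,\ t\ge0\}$ corresponds to $y_2=0$, and $|y_2|^2=r-t$. For circle-invariant data, (2.1) is the Hermitian Yang–Mills equation on $\mathbb C^2$, and $E(\eta)$ is a constant multiple of $\int_{\mathbb C^2}|\bar\partial\eta|^2_h$.

A *modification of type* $\lambda$ is a holomorphic map $g:\{0<|z|\le4\}\to G_{\mathbb C}$ whose germ at $0$ has the form $\gamma z^\lambda\gamma'$, with $\gamma,\gamma'$ holomorphic at $0$. It defines a circle-equivariant holomorphic bundle $\mathcal E_g$ with three local frames:

- the lower frame $1$, where $y_2\ne0$;
- the upper frame $g$, where $y_1\neq0$;
- the frame $\gamma y_2^\lambda$, near the origin.

Sections and metrics are written in the lower frame. A section $u$, or a metric $h$, is *smooth* if $f^{-1}\cdot u$, or $f^*hf$, is smooth on the domain of each frame $f$.

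A monopole has a *Dirac singularity of charge* $\lambda$ if it is locally given by a smooth metric on some $\mathcal E_g$ with $g$ of type $\lambda$. This is Kronheimer's condition [Kr] that it lift to a smooth invariant instanton. It implies
$$|\Phi|=|\lambda|/2r+o(1/r),\qquad|\nabla_A\Phi|=O(r^{-2}). \tag{2.2}$$

### 2.3. The moduli space and its compactification

A monopole on $Y$ determines modifications $g_1,\dots,g_n$. Let $f_j^-$ be the product, in order of increasing $t$, of those $g_i$ for which $p_i$ lies vertically below $p_j$. Put $f_j^+=f_j^-g_j$. The frames $f_j^\pm$ are valid across the axis just above and just below $p_j$, and each is determined up to a holomorphic change of frame.

Thus the monopole gives a point of the open stratum $X^\circ$ of a normal projective variety $X$. This variety is the product, over the vertical lines containing singular points, of the convolution varieties
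$$\overline{\mathrm{Gr}}{}^{\lambda_{j_1}}\,\tilde\times\cdots\tilde\times\ \overline{\mathrm{Gr}}{}^{\lambda_{j_m}} .$$
The following correspondence is due to [KW]; see [N, CH, HW] for proofs in closely related settings.

**Proposition 2.1.** *Each $x\in X^\circ$ comes from a unique monopole $h_x$, which depends smoothly on $x$. Thus $\mathcal M=X^\circ$.*

*Proof.* Double $Y$ across $t=t_+$, placing the inverse modification at the mirror image of each $p_j$. Let $V$ be the harmonic function on the double which equals $1$ on the boundary and has a pole $1/2r$ at each of the $2n$ points. It is even, so $*dV$ has no flux through the middle copy of $\Sigma$. Hence $*dV$ is the curvature of a connection $\theta$ on a circle bundle.

Adding one fixed point over each pole, the Gibbons–Hawking metric $Vg_Y+V^{-1}\theta^2$ becomes a Kähler metric on a compact complex surface with boundary. As in §2.2, $x$ defines an equivariant holomorphic bundle on this surface, trivialized near the boundary, and (2.1) is the Hermitian Yang–Mills equation for invariant metrics.

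By (C) there is a unique solution equal to $1$ on the boundary. By uniqueness it is invariant under the circle and under the reflection, so it satisfies $\partial_th=0$ at $t_+$. Two monopoles giving the same $x$ agree by (A). Smooth dependence follows from the implicit function theorem, the linearization being a Dirichlet Laplacian. ∎

We use the standard charts on $X$ (see [BF, §2], [Z, §2]). Let $\Omega$ be the group of elements of $G_{\mathbb C}[z^{-1}]$ equal to $1$ at $\infty$. For dominant $\mu\le\lambda$, put
$$P^+=z^\mu\Omega z^{-\mu}\cap G_{\mathbb C}[z],\qquad P^-=z^\mu\Omega z^{-\mu}\cap\Omega .$$
The group $P^+$ is finite dimensional, and $(b,w)\mapsto bwz^\mu$ is an open embedding of $P^+\times P^-$ in the affine Grassmannian. The transverse slice
$$\overline W=\{w\in P^-:wz^\mu\in\overline{\mathrm{Gr}}{}^\lambda\}$$
is an affine variety. Its point $w=1$ lies on the stratum of $z^\mu$, and all its other points lie on larger strata. Let $W$ be its part in the open stratum.

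Every point of $X$ is the centre $b_j=w_j=1$ of a chart
$$g_j=\gamma_j\,b_j\,w_j\,z^{\mu_j},\qquad (b_j,w_j)\in P_j^+\times\overline W_j, \tag{2.3}$$
where the $\gamma_j$ are fixed entire maps. Along any path in this chart, $g_j^{-1}\dot g_j$ is a polynomial in $z^{-1}$ of bounded degree with no constant term.

From now on $x\in\mathcal M$ ranges over a bounded part of one such chart. **All constants are uniform in $x$, in particular as $x$ approaches $X\setminus\mathcal M$.**

### 2.4. The tangent space

Consider a variation $\dot g$ of a modification through modifications of the same type, and put $\zeta=\dot gg^{-1}$. A *potential* for it is a smooth function $\eta$, defined off the closed upper half-axis, such that $\eta-\zeta$ is a smooth section of $\mathcal E_g$ across the open upper half-axis. No condition is imposed at the origin. The expression $\mathcal D\eta$ is then smooth away from the origin.

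Similarly, a potential for $v=(\dot g_j)\in T_x\mathcal M$ is a smooth function $\eta$ on $Y\setminus\Gamma$ which vanishes at $t=t_-$ and satisfies the following condition. For each $j$, $\eta-\dot f_j^+(f_j^+)^{-1}$ is a smooth section across the part of the axis above $p_j$ and below the next singular point, if there is one.

**Lemma 2.2.** *We have $\|v\|^2=\inf E_Y(\eta)$, the infimum being over all potentials for $v$.*

*Proof.* Identify the bundles along a path tangent to $v$ by smooth isometries respecting the trivializations at $t_-$. In the base frame, the derivative of this identification is a potential $\eta$. The resulting variation $(a,\phi)$ of the monopole satisfies
$$(a_t-i\phi,\ 2e^{-\varphi}a_{\bar z})=\mathcal D\eta,\qquad |a|^2+|\phi|^2=|\mathcal D\eta|_h^2 .$$
An infinitesimal gauge transformation adds to $\eta$ a smooth real section $\xi$ vanishing at $t_-$.

Pair the linearization of the third Bogomolny equation with such a $\xi$ and integrate by parts. There is no boundary term, since $\xi=0$ at $t_-$ and $\phi=0$ at $t_+$. The result is
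$$\operatorname{Re}\langle\mathcal D\eta,\mathcal D(i\xi)\rangle=0. \tag{2.4}$$
This holds for every solution of the linearized problem. So the infimum in (1.2) is unchanged if $\xi$ is allowed to be complex.

Any other potential of finite energy differs from $\eta$ by a section $u$ which is smooth away from the $p_j$ and has $\mathcal Du\in L^2$. Apply Lemma A.1 to a cut-off of $u$ in a holomorphic frame near $y=0$, and let the inner radius tend to zero. We get $u/|y|\in L^2$ on $\mathbb C^2$ near $0$. Hence cutting $u$ off in $|y|\le\delta$ changes the energy by $o(1)$ as $\delta\to0$. ∎

## 3. Localization of the metric

### 3.1. A priori bounds

**Lemma 3.1.** (a) *The matrices $h_x$ are uniformly bounded on compact subsets of $Y\setminus\Gamma$.*

(b) *The matrices $(f_j^+)^*h_xf_j^+$ are uniformly bounded on compact subsets of the ball $r<4$ about $p_j$ which avoid the closed lower half-axis. The same holds for $f_j^-$ and the upper half-axis.*

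*Proof.* Let $\psi_j\ge0$ solve $\Delta\psi_j=-4\pi\delta_{\Gamma_j}$, with Dirichlet condition at $t_-$ and Neumann condition at $t_+$. In coordinates centred at $p_j$, we have $\psi_j=-\log(r-t)+O(1)$ near $\Gamma_j$. Let $\Lambda_j$ be the largest eigenvalue of $\lambda_j$ on $\mathfrak g_{\mathbb C}$, and put $\psi=\sum\Lambda_j\psi_j$.

Since $h_x$ is smooth in the frames of §2.2 and $|y_2|^2=r-t$, we have $\sigma(h_x,1)\le\psi+C_x$ near $\Gamma$. Here $C_x$ is not assumed uniform. For $\delta>0$ the function
$$\sigma(h_x,1)-\psi-\delta\textstyle\sum_j\psi_j$$
is subharmonic by (A), and tends to $-\infty$ at $\Gamma$. It vanishes at $t_-$ and satisfies the Neumann condition at $t_+$. It is therefore non-positive. Letting $\delta\to0$ gives $\sigma(h_x,1)\le\psi$, which proves (a).

The maps $f_j^\pm$ have poles of bounded order and are bounded on $|z|=4$. So
$$\sigma\big((f_j^\pm)^*h_xf_j^\pm,1\big)\le\psi+C+C\big|\log|z|\big| .$$
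The left side is subharmonic where the frame is valid, and the right side is a fixed integrable function. The mean value inequality gives (b). ∎

### 3.2. The local norm

Call a smooth solution $h$ of (2.1) on $\mathcal E_g$ over $\{r\le3\}$ *controlled* if, on the shell $\frac12\le r\le3$,
$$h\lesssim1\ \text{ where }t\le|z|,\qquad g^*hg\lesssim1\ \text{ where }t\ge-|z| .$$
By Lemma 3.1, $(f_j^-)^*h_xf_j^-$ is a controlled solution on $\mathcal E_{g_j}$.

If $h$ and $h'$ are both controlled, then $\sigma(h,h')$ is smooth and subharmonic on a ball in $\mathbb C^2$ and is bounded on its boundary. So **any two controlled solutions are uniformly comparable on the whole ball**, however concentrated their curvature may be.

Fix a smooth function $\kappa$ of $t/|z|$, equal to $0$ for $t\le-|z|/2$ and to $1$ for $t\ge|z|/2$. Then $\kappa\zeta$ is a potential, in general of infinite energy at the origin. Let $S=\{1\le r\le2\}$ and $|\zeta|=\max_{|z|=4}|\zeta(z)|$. Using any controlled solution, define
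$$N(g,\dot g)^2=|\zeta|^2+\inf_\eta\Big(E_{\{r\le2\}}(\eta)+\int_S|\eta-\kappa\zeta|_h^2\Big), \tag{3.1}$$
where $\eta$ runs over potentials on $\{r\le 2\}$. The choice of solution affects $N$ only by a uniform factor. Since $\zeta$ has a pole of bounded order, $|\zeta|$ bounds $\zeta$ on compact subsets of the punctured disc.

**Proposition 3.2.** *For $v=(\dot g_j)\in T_x\mathcal M$,*
$$\|v\|^2\simeq\sum_jN(g_j,\dot g_j)^2. \tag{3.2}$$

*Proof.* Put $\zeta_j=\dot g_jg_j^{-1}$. Let $\kappa_j$ be $\kappa$ centred at $p_j$, and let $\chi(z)$ equal $1$ for $|z|\le2$ and $0$ for $|z|\ge3$. We have
$$\dot f_j^+(f_j^+)^{-1}=\dot f_j^-(f_j^-)^{-1}+f_j^-\cdot\zeta_j .$$
Hence
$$\eta_0=\sum_j\chi\,\kappa_j\,f_j^-\cdot\zeta_j$$
is a potential for $v$, each term being supported in the vertical tube through $p_j$. Outside the unit balls about the $p_j$, $\mathcal D\eta_0$ is supported in a fixed compact set disjoint from the axes. By Lemma 3.1(a), its energy there is $\lesssim\sum|\zeta_j|^2$.

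Suppose local potentials $\eta_j$ are given. Let $\chi_j$ be a cut-off equal to $1$ for $r\le1$ and to $0$ for $r\ge2$ about $p_j$. Then
$$\eta=\eta_0+\sum_j\chi_j\,f_j^-\cdot(\eta_j-\kappa\zeta_j)$$
is a potential for $v$, and $\mathcal D\eta=f_j^-\cdot\mathcal D\eta_j$ on the unit ball about $p_j$. With Lemma 2.2, this proves $\lesssim$ in (3.2).

Conversely, let $\eta$ be a potential for $v$, of energy $E$. It vanishes at $t_-$, so integration in $t$ and Lemma 3.1(a) give, on each tube,
$$\int_{\frac12\le|z|\le3}|\eta|^2\lesssim E. \tag{3.3}$$

We next bound the $\zeta_j$. Fix $t\in[\frac34,2]$ in coordinates centred at $p_j$. The function $F=(f_j^+)^{-1}\cdot\eta(t,\cdot)$ is the sum of a smooth function and the meromorphic function $Q_j=(f_j^+)^{-1}\dot f_j^+$. Let $\chi'$ be a cut-off supported in $|z|<1$ and equal to $1$ on $|z|\le\frac12$. Then for $i\ge0$,
$$\pi\operatorname{Res}_0(z^iQ_j)=-\int_{z\ne0}z^i\,\partial_{\bar z}(\chi'F).$$
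Average over $t$, and use (3.3) and Lemma 3.1(b). The principal part of $Q_j$ is then $\lesssim E^{1/2}$. Now
$$Q_j=g_j^{-1}\cdot\big((f_j^-)^{-1}\dot f_j^-\big)+g_j^{-1}\dot g_j,$$
and the last term equals its own principal part. Induction up each vertical line gives $|\zeta_j|\lesssim E^{1/2}$ for all $j$.

Finally put $u=\eta-\eta_0$, a smooth section away from the $p_j$. Its $L^2$ norm on $S\cap\{|z|\ge\frac12\}$ is $\lesssim E^{1/2}$ by (3.3). The rest of $S$ lies in $\frac34\le\pm t\le2$. There we apply, on each horizontal disc, the Cauchy estimate
$$\|F\|_{L^2(|z|\le\frac12)}\lesssim\|\partial_{\bar z}F\|_{L^2(|z|\le1)}+\|F\|_{L^2(\frac12\le|z|\le1)}$$
to $F=(f_j^\pm)^{-1}\cdot u$. By Lemma 3.1(b) we obtain $\int_S|u|_h^2\lesssim E$. Using the local potential $\kappa\zeta_j+(f_j^-)^{-1}\cdot u$ in (3.1) gives $N(g_j,\dot g_j)^2\lesssim E$. ∎

The directions along the stratum can now be split off. For $w\in W$ write $N(w,\dot w)=N(wz^\mu,\dot wz^\mu)$.

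**Proposition 3.3.** *If $g=\gamma bwz^\mu$ as in (2.3), then $N(g,\dot g)^2\simeq|\dot b|^2+N(w,\dot w)^2$.*

*Proof.* Multiplication by $\gamma b$ is an isomorphism $\mathcal E_{wz^\mu}\to\mathcal E_g$ which takes controlled solutions to controlled solutions. Under it, $\dot gg^{-1}$ corresponds to $\xi+\zeta$, where $\xi=b^{-1}\dot b$ and $\zeta=\dot ww^{-1}$.

The element $\xi$ is a polynomial in $z$, and $\zeta$ is a polynomial in $z^{-1}$ without constant term. Hence $|\xi+\zeta|\simeq|\xi|+|\zeta|$. Also, $\eta$ is a potential for $\zeta$ if and only if $\eta+\xi$ is a potential for $\xi+\zeta$. The two have the same energy. Their shell terms in (3.1) differ by $(1-\kappa)\xi$, whose norm on $S$ is $\lesssim|\xi|$. ∎

## 4. The bubbling cones

Fix $\mu<\lambda$, and let $w\in W$ and $g=wz^\mu$. The bundle $\mathcal E_g$ is now defined over all of $\mathbb C^2$.

The two conditions defining $P^-$ say precisely that
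$$w'=y_2^{-\mu}\,w\,y_2^{\mu}=1+\sum_{i,j\ge1}c_{ij}\,y_1^{-i}y_2^{-j}. \tag{4.1}$$
Only finitely many of the matrices $c_{ij}$ occur on $\overline W$, and they are coordinates on it. Write $|w-1|$ for their Euclidean norm, and put $W_\varepsilon=\{w\in W:|w-1|\le\varepsilon\}$.

For $s>0$ define
$$w_s(z)=s^{\mu/2}\,w(z/s)\,s^{-\mu/2}. \tag{4.2}$$
This action preserves the strata of $\overline W$ and multiplies $c_{ij}$ by $s^{(i+j)/2}$. It therefore contracts $\overline W$ to the point $1$ as $s\to0$.

### 4.1. The model solution

Let $\varepsilon$ be small and $w\in W_\varepsilon$. Over $r\ge\frac12$ the bundle $\mathcal E_g$ has the smooth frame
$$e=y_2^\mu\exp(\kappa\log w').$$
This is understood to be $y_2^\mu$ where $\kappa=0$, and $wy_2^\mu=gy_1^{-\mu}$ where $\kappa=1$. In the intermediate region $|y_1|\simeq|y_2|$. There $w'-1=O(\varepsilon|y|^{-2})$ by (4.1), with the corresponding bounds on derivatives. Thus
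$$\beta:=e^{-1}\bar\partial e=O(\varepsilon|y|^{-3}). \tag{4.3}$$
The metric $k$ for which $e$ is unitary is circle-invariant. It has curvature $O(|y|^{-4})$ on $\mathbb C^2$, so $\mathcal B(k)=O(r^{-3})$.

**Lemma 4.1.** *There is a unique smooth solution $h^w$ of (2.1) on $\mathcal E_g$ over $\mathbb C^2$ with $\sigma(h^w,k)\to0$ at infinity. Uniformly for $w\in W_\varepsilon$, we have $h^w\simeq k$ on $r\ge\frac12$. In particular $h^w$ is controlled.*

*Proof.* Existence is a standard exhaustion argument, as in [Ba]. Extend $k$ to a smooth invariant metric on $\mathbb C^2$, and use (C) to solve the Dirichlet problem with boundary value $k$ on larger and larger balls. By (A), $\sigma$ of these solutions and $k$ is bounded by the Newtonian potential of a function which is $O(|y|^{-4})$. This potential tends to zero at infinity, and (B) gives a convergent subsequence. Uniqueness follows from (A).

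These bounds are not uniform in $w$. To obtain uniform ones, let $h$ be a controlled solution on $\mathcal E_g$; Lemma 3.1 with $n=1$ provides one. On the shell $\frac12\le r\le3$ we have $h\simeq k$, so $\sigma(h^w,h)$ and $\sigma(h^w,k)$ differ there by a uniformly bounded amount.

Let $m=\max_{r=1/2}\sigma(h^w,k)$. By (A) and the maximum principle in the exterior region,
$$\sigma(h^w,k)\le\frac m{2r}+Cr^{-1/2}\qquad(r\ge\tfrac12). \tag{4.4}$$
On the other hand $\sigma(h^w,h)$ is subharmonic on $r\le3$. Therefore
$$m\le\max_{r=3}\sigma(h^w,k)+C\le m/6+C'.$$
So $m$ is uniformly bounded, and (4.4) finishes the proof. ∎

### 4.2. Homogeneity

Let $\dot w$ be tangent to $W$, and put $\zeta=\dot ww^{-1}$. Using the metric $h^w$, define
$$N_\infty(w,\dot w)^2=\inf E_{\mathbb R^3}(\eta),$$
the infimum being over potentials which equal $\kappa\zeta$ for large $r$.

Let $0<s\le1$, and write $\mathbf x=(t,z)$. Dilation by $s$, combined with multiplication by $s^{\mu/2}$, is an isomorphism from $\mathcal E_{wz^\mu}$ to $\mathcal E_{w_sz^\mu}$. It matches the frames $e$ for large $r$. By uniqueness in Lemma 4.1, it takes $h^w$ to $h^{w_s}$.

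It also takes a competitor $\eta(\mathbf x)$ in the infimum to the competitor $s^{\mu/2}\cdot\eta(\mathbf x/s)$, and multiplies its energy by $s^{3-2}=s$. Hence
$$N_\infty(w_s,\dot w_s)^2=s\,N_\infty(w,\dot w)^2. \tag{4.5}$$

**Proposition 4.2.** *If $\varepsilon$ is small enough, then $N\simeq N_\infty$ on $W_\varepsilon$. Consequently, uniformly for $w\in W_\varepsilon$ and $0<s\le1$,*
$$N(w_s,\dot w_s)^2\simeq s\,N(w,\dot w)^2 .$$

*Proof.* We use $h^w$ in (3.1). Given a potential $\eta$ on $\{r\le2\}$, replace it by $\kappa\zeta+\chi(\eta-\kappa\zeta)$, where $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge2$.

The function $\zeta'=y_2^{-\mu}\cdot\zeta$ is a combination of boundedly many monomials $y_1^{-i}y_2^{-j}$ with $i,j\ge1$. It follows that $|\mathcal D(\kappa\zeta)|_k\lesssim|\zeta|r^{-2}$ for $r\ge1$. Thus $E_{\{r\ge1\}}(\kappa\zeta)\lesssim|\zeta|^2$, and so $N_\infty\lesssim N$.

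For the converse, let $\eta$ be a competitor for $N_\infty$. On $r\ge1$ write $\eta=\kappa\zeta+e\cdot u$. Then $u$ is a smooth function on the exterior of a ball in $\mathbb C^2$, vanishing for large $|y|$. By (4.1) and (4.3),
$$e^{-1}\cdot\bar\partial\eta=\bar\partial u+\zeta'\,\bar\partial\kappa+O\big(\varepsilon|u||y|^{-1}+\varepsilon|\zeta||y|^{-3}\big).$$
Take $L^2$ norms over this exterior region. Lemma A.2 and the bound $h^w\simeq k$ give
$$\|u/|y|\|+|\zeta|\le C\,E_{\{r\ge1\}}(\eta)^{1/2}+C\varepsilon\big(\|u/|y|\|+|\zeta|\big).$$
For small $\varepsilon$ the last term is absorbed on the left. This bounds both $|\zeta|$ and the shell term in (3.1) by the energy of $\eta$, so $N\lesssim N_\infty$. The final statement follows from (4.5). ∎

### 4.3. The radial vector field

Let $Z=\frac{d}{ds}w_s\big|_{s=1}$ be the generator of the action (4.2).

**Proposition 4.3.** *We have $N(w,Z)\lesssim1$ on $W_\varepsilon$.*

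*Proof.* Since $w_sz^\mu=s^{\mu/2}g(z/s)s^{\mu/2}$, the vector $Z$ corresponds to
$$\zeta=\tfrac\mu2-z(\partial_zg)g^{-1}+g\cdot\tfrac\mu2 ,$$
and $|\zeta|\lesssim1$. Put $h=h^w$, $h_+=g^*hg$, and
$$\eta=\tfrac\mu2+z\,h^{-1}\partial_zh .$$
Then
$$\eta-\zeta=g\cdot\big(z\,h_+^{-1}\partial_zh_+-\tfrac\mu2\big),$$
so $\eta$ is a potential. By Lemma 4.1 and (B), the derivatives of $h$ and $h_+$ are uniformly bounded on the respective parts of $S$. Hence $\eta-\kappa\zeta$, $\Phi$ and $\nabla_A\Phi$ are uniformly bounded on $S$.

The components of $\mathcal D(h^{-1}\partial_zh)$ are combinations of components of $F_A$ and $\nabla_A\Phi$. So $|\mathcal D\eta|_h\lesssim|z||\nabla_A\Phi|$, and it remains to bound $\int_{r\le2}|z|^2|\nabla_A\Phi|^2$.

The Bogomolny equations and the Bianchi identity give $\Delta|\Phi|^2=2|\nabla_A\Phi|^2$, and show that $|\Phi|$ is subharmonic. By (2.2) and the maximum principle, $|\Phi|\le|\lambda|/2r+C$ on $r\le2$, with a uniform constant. Green's formula now gives
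$$2\int_{r\le2}|z|^2|\nabla_A\Phi|^2=4\int_{r\le2}|\Phi|^2+O(1)\lesssim1 .$$
Here the $O(1)$ term comes from $r=2$. The contribution of a small sphere about the origin tends to zero by (2.2). ∎

## 5. The metric

*Proof of Theorem 1.1.* Take a chart (2.3) centred at $x$. Put $\overline W=\prod_j\overline W_j$ and $W=\prod_jW_j$, with the diagonal action (4.2). Factors with $\mu_j=\lambda_j$ are points, and $W$ has complex dimension $c$. Let $\mathbb B$ be a small ball about the identity in $\prod_jP_j^+$, and let $g_W$ be the restriction of $g_{\mathcal M}$ to $W$.

By Propositions 3.2 and 3.3,
$$g_{\mathcal M}\simeq g_{\mathbb B}+g_W,\qquad g_W\simeq\sum_jN(w_j,\dot w_j)^2 .$$
The first term in (3.1) shows that $g_W$ dominates the Euclidean metric in the coordinates $c_{ij}$.

Let $\overline L$ and $L$ be the intersections of $\overline W$ and $W$ with the sphere $|w-1|=\varepsilon$, for $\varepsilon$ as in Proposition 4.2. All weights of the action are at least one, so $Z|w-1|^2\ge2\varepsilon^2$ on this sphere. Thus $L$ is a smooth hypersurface in $W$, and $(s,w)\mapsto w_s$ identifies the cone on $\overline L$ with a neighbourhood of $1$ in $\overline W$. Let $g_L$ be the restriction of $g_W$ to $L$.

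At a point of $L$, write a tangent vector to $W$ as $v=\alpha Z+v'$ with $v'\in TL$. Applying $d|w-1|^2$ gives $|\alpha|\lesssim\|v\|$. Proposition 4.3 gives $\|Z\|\lesssim1$. Therefore
$$\|v\|^2\simeq\alpha^2+\|v'\|^2 .$$
Transporting this along the action by Proposition 4.2, we obtain on $(0,1)\times L$
$$g_W\simeq s\Big(\frac{ds^2}{s^2}+g_L\Big).$$
Setting $R=\sqrt s$ gives (1.3). ∎

## 6. Harmonic forms

For a Riemannian manifold, $H^*_{(2)}$ denotes the cohomology of the complex of forms $u$ with $u,du\in L^2$. We say that *Stokes' theorem holds* if compactly supported forms are dense in this complex for the graph norm. These notions depend only on the quasi-isometry class of the metric.

We use the following results of Cheeger [Ch, §§2–3]. Let $L$ have dimension $2c-1$ and finite-dimensional $H^*_{(2)}(L)$. Let $C(L)$ be $(0,1)\times L$ with the metric $dR^2+R^2g_L$.

1. Taking the product with a Euclidean ball does not change $L^2$ cohomology.
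2. Restriction identifies $H^q_{(2)}(C(L))$ with $H^q_{(2)}(L)$ for $q<c$, and $H^q_{(2)}(C(L))=0$ for $q\ge c$.
3. If Stokes' theorem holds on $L$, then every form on $C(L)$ with $u,du\in L^2$ which vanishes near $R=1$ is a graph-norm limit of compactly supported forms.

*Proof of Theorem 1.2.* Let $\mathcal L^\bullet$ be the complex of sheaves on $X$ whose sections over $U$ are the forms $u$ on $U\cap\mathcal M$ such that $u$ and $du$ are square integrable near each point of $U$. Smooth functions of the chart coordinates have bounded differential, by (3.1) and (3.2). So these sheaves are fine, and their hypercohomology is $H^*_{(2)}(\mathcal M)$.

We prove two statements by induction on the codimension of the strata: that $\mathcal L^\bullet$ is the intersection complex, and that its compactly supported sections are limits of forms with compact support in $\mathcal M$. Both are clear over $\mathcal M$.

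Let $x$ lie on a stratum of complex codimension $c$, and take a neighbourhood as in Theorem 1.1. The complement of that stratum in the neighbourhood is
$$U^*=\mathbb B\times(0,1)\times\overline L ,$$
and it meets only larger strata. By the Poincaré lemma in the first two factors, the hypercohomology of $\mathcal L^\bullet$ over $U^*$ is $H^*_{(2)}(L)$. By induction it is also $IH^*(U^*)$, so it is finite dimensional.

Facts 1 and 2 now apply to the shrinking product neighbourhoods of $x$. They show that the stalk cohomology of $\mathcal L^\bullet$ at $x$ vanishes in degrees $q\ge c$, and maps isomorphically to the hypercohomology of the punctured neighbourhoods for $q<c$. These are the axioms which characterize the intersection complex [GM].

The inductive approximation statement on $U^*$ implies Stokes' theorem on $L$. To see this, multiply forms on $L$ by compactly supported forms in the other variables. A form supported near $x$ can be mollified along $\mathbb B$, and then approximated by finite sums of products of forms on $\mathbb B$ and on $C(L)$. Fact 3 completes the induction.

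Thus $H^*_{(2)}(\mathcal M)\cong IH^*(X)$, and the minimal and maximal extensions of $d$ agree. The cohomology is finite dimensional, so $d$ has closed range. Its adjoint is the maximal extension of $d^*$. The Hodge decomposition therefore gives $\mathcal H^*(\mathcal M)\cong H^*_{(2)}(\mathcal M)$.

The geometric Satake correspondence [L, Gi, MV] identifies $IH^*(\overline{\mathrm{Gr}}{}^\lambda)$ with $V^\lambda$, with the stated grading, and takes convolution to tensor product. With the Künneth formula, this proves (1.4).

Finally let $n=1$ and $\lambda\ne0$. The Kähler form $\omega$ is closed, because by (2.4) it descends from the constant form given by the imaginary part of the $L^2$ inner product. It is also bounded.

Consider the fine complex of sheaves on $X$ formed by the locally bounded measurable forms on $\mathcal M$ with locally bounded differential. The radial homotopy of $\mathbb B\times C(L)$ converges on bounded forms of positive degree. The links $L$ are connected because $X$ is normal. So this complex resolves the constant sheaf. Hence $\omega$ defines a class in $H^2(X)$, and its action on $H^*_{(2)}(\mathcal M)$ is the usual action of that class on $IH^*(X)$.

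The class is non-zero. Otherwise $\omega^d$ would be the differential of a bounded form, and Stokes' theorem would contradict $\int_{\mathcal M}\omega^d>0$; the volume is finite because $H^0_{(2)}(\mathcal M)=IH^0(X)\ne0$. The space $H^2(X)$ is spanned by the ample class, which acts on $V^\lambda$ as a principal nilpotent element [Gi]. ∎

## Appendix A. Linear analysis

All norms in this appendix are $L^2$ norms over $\{|y|\ge\tau_0\}\subset\mathbb C^2$. The function $u$ is smooth on this region and vanishes for large $|y|$. No condition is imposed at $|y|=\tau_0$.

**Lemma A.1.** *We have $\|u/|y|\|\le C\|\bar\partial u\|$, with $C$ independent of $\tau_0$.*

*Proof.* Put $\tau=|y|$ and
$$\mathsf R=\bar y_1\partial_{\bar y_1}+\bar y_2\partial_{\bar y_2},\qquad\mathsf T=y_2\partial_{\bar y_1}-y_1\partial_{\bar y_2}.$$
Then $|\mathsf Ru|^2+|\mathsf Tu|^2=\tau^2\sum_i|\partial_{\bar y_i}u|^2$. By orthogonality we may assume that $u$ has a single weight $\ell$ under $y\mapsto e^{i\theta}y$.

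Suppose $\ell\ge0$. We have $2\mathsf R=\tau\partial_\tau-\ell$, and along each ray
$$-2\operatorname{Re}\int\bar u\,\mathsf Ru\ \tau\,d\tau=\tfrac12\tau_0^2|u(\tau_0)|^2+(1+\ell)\int|u|^2\,\tau\,d\tau .$$
Hence $\|u/\tau\|\le2\|\mathsf Ru/\tau\|$.

Suppose $\ell<0$. The operator $\mathsf T$ is tangent to the spheres, and $[\mathsf T^*,\mathsf T]=-\ell$ on functions of weight $\ell$. Hence $\|\mathsf Tu/\tau\|^2\ge|\ell|\,\|u/\tau\|^2$. ∎

**Lemma A.2.** *Fix $\tau_0>0$ and finitely many monomials $y_1^{-i}y_2^{-j}$ with $i,j\ge1$. If $\zeta'$ is a linear combination of them, and $|\zeta'|$ denotes the norm of its coefficients, then*
$$\|u/|y|\|+|\zeta'|\le C\,\|\bar\partial u+\zeta'\,\bar\partial\kappa\| .$$

*Proof.* Put $\alpha=\bar\partial u+\zeta'\bar\partial\kappa$, and integrate
$$\alpha\wedge y_1^{i-1}y_2^{j-1}\,dy_1\wedge dy_2$$
over a sphere $|y|=\tau$. The term containing $u$ is exact. The other term reduces to an integral over the torus $|y_1|=|y_2|$, and equals $\pm(2\pi)^2$ times the coefficient of $y_1^{-i}y_2^{-j}$ in $\zeta'$. Averaging over $\tau\in[\tau_0,2\tau_0]$ gives $|\zeta'|\lesssim\|\alpha\|$.

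Since $\zeta'\bar\partial\kappa=O(|\zeta'||y|^{-3})$ is square integrable, it follows that $\|\bar\partial u\|\lesssim\|\alpha\|$. Now apply Lemma A.1. ∎
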